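\documentclass[reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\def\eps{\varepsilon}
\def\e{\mathrm e}
\def\im{\mathrm i}
\def\1{{\mathbf 1}}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\E{\mathbb E}
\def\Pr{\operatorname{Prob}}
\def\Im{\operatorname{Im}}
\def\dist{\operatorname{dist}}
\def\diam{\operatorname{diam}}
\def\Tr{\operatorname{Tr}}
\def\tr{\operatorname{tr}}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\def\cN{\mathcal N}
\def\cP{\mathcal P}
\def\cR{\mathcal R}
\def\cU{\mathcal U}
\def\cZ{\mathcal Z}
\def\hH{\widehat H}
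\def\hG{\widehat G}

\begin{document}
\title[Exponential localization with singular disorder]
{Exponential Dynamical Localization for Random Schr\"odinger
Operators with Singular Disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider alloy-type Schr\"odinger operators, in any dimension,
whose single-site potentials cover space. The couplings are
independent, bounded and non-degenerate, and may be Bernoulli
variables. Near the bottom of the spectrum we prove that the disorder
average of the transition amplitude, maximized over time, decays
exponentially with distance. Beyond one dimension such a bound was
known only for regular distributions, while for Bernoulli couplings
the exceptional probabilities were bounded by a power law. The proof
also applies to the lattice Anderson--Bernoulli model, where it gives
in addition H\"older continuity of the integrated density of states
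near the edge. Spectral averaging is replaced by a procedure which
screens resonances inside growing regions, and by a small-ball bound
for monotone matrix-valued functions of independent variables.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Alloys with singular disorder}

We study the operators
\begin{equation}\label{eq:H}
  H \ = \ H_0+\sum_{j\in\Z^d}\omega_j u_j , \qquad H_0=-\Delta+V_0 ,
\end{equation}
in $L^2(\R^d)$, $d\ge1$. The background $V_0$ is periodic and is
normalized so that $\inf\sigma(H_0)=0$. The $u_j$ are non-negative
bumps whose sum is bounded away from zero. The disorder strength is
included in them and is arbitrary. The couplings $\omega_j\in[0,1]$
are independent, with variances bounded below. The precise conditions,
denoted by $\cA$, are in Section~\ref{sec:assumptions}.

Aizenman, Elgart, Naboko, Schenker and Stolz \cite{AENSS} carried the
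fractional moment method over to such operators. They obtained
dynamical localization with exponential decay in the mean, provided
the couplings have bounded densities. They singled out the Bernoulli
distribution, which describes a binary alloy, as a case that averaging
methods may be unable to reach. Our purpose is to show that at the
bottom of the spectrum their conclusion requires no regularity of the
distribution.

\subsection{Exponential decay of the averaged correlator}

Let $\chi_p$ be the indicator function of the unit cube centered at
$p\in\R^d$, and let $P_I(H)$ be the spectral projection of $H$ for $I$.

\begin{thm}\label{thm:main}
Let $H$ satisfy $\cA$. There are $E_1>0$, $\mu>0$ and $C<\infty$ such
that, with $I=[0,E_1]$,
\begin{equation}\label{eq:main}
  \E\Big(\sup_{|g|\le1}\norm{\chi_p\,g(H)P_I(H)\,\chi_q}\Big)
  \ \le\ C\,\e^{-\mu|p-q|}\qquad(p,q\in\R^d).
\end{equation}
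The supremum runs over the Borel functions bounded by one.
\end{thm}

If the $u_j$ are translates of one function, then i.i.d.\ couplings
with any non-degenerate compactly supported law can be brought to the
form \eqref{eq:H} with $0$ in the support of the law. The almost sure
spectrum then begins at $0$. Three consequences of \eqref{eq:main} are
worth recording.

\noindent{\em (1) Dynamics.} Taking $g(E)=\e^{-\im tE}$ and summing
over unit cubes, we get for $\mu'<\mu$
\[
 \E\Big(\sup_t\big\|\e^{\mu'|q|}\,\e^{-\im tH}P_I(H)\chi_0\big\|\Big)<\infty ,
\]
where $\e^{\mu'|q|}$ acts by multiplication.

\noindent{\em (2) Spectrum.} Almost surely the spectrum in $I$ is pure
point, with exponentially decaying eigenprojections. The deduction
from \eqref{eq:main} by the RAGE theorem, given in
\cite[Section~2.5]{AENSS}, does not involve the law of the couplings.

\noindent{\em (3) Fermi projections.} Since $H\ge0$, the bound
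\eqref{eq:main} covers all the projections $P_{(-\infty,E_F)}(H)$ with
$E_F\in I$.

\subsection{A substitute for averaging}

A Bernoulli variable cannot smooth out a pole of the resolvent. We
therefore do not try to bound the resolvent where a resonance sits. We
bound it outside a finite region around the resonance, uniformly in
the couplings near that region which have not yet been inspected. A
region for which this is possible will be called screened.

At low energy, resonances come from rare cells in which the potential
is too small. Adding a rank one term in each such cell produces an
operator with a spectral gap. Whether these terms can be removed again
is decided by a finite Birman--Schwinger matrix $F$. We compare $F$
with the total influence $M$ which the uninspected couplings have on
it. Directions in which $F$ dominates $M$ can be removed at almost no
cost outside the region, however small $F$ may be. For this reason no
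quantitative lower bound on $M$ is needed.

When the region grows by one layer, $M$ shrinks by a fixed factor, and
with a fixed probability the couplings in the layer move $F$ in a fixed
fraction of all directions. The number of layers needed thus has an
exponential tail, apart from a delay of the order of the squared
logarithm of the volume. Growing regions run into each other, but a
Peierls argument shows that their final diameters still have
exponential tails.

\subsection{A fixed-energy bound}\label{sec:fixed}

To state the outcome of this construction we need some notation. All
distances are taken in the maximum norm. For a large integer $\ell$,
divide $\R^d$ into the {\em cells} $Q_v=\ell(v+[0,1)^d)$, $v\in\Z^d$.
We identify a cell with its label, and measure distances between cells
by their labels. For a set $A$ of cells, $Q_A$ is their union and
$\1_A$ is the indicator of $Q_A$. We put
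\[
 A^{+t}=\{v:\dist(v,A)\le t\},\qquad \partial A=A^{+1}\setminus A .
\]
Given a cell $x$, let $\Lambda_r(x)=\{v:|v-x|\le r\}$ and
$\Sigma_r=\{v:|v-x|=r\}$, and write $\1_{[r]}=\1_{\Sigma_r}$.

Let $r_0$ be the radius of the bumps. A site $j$ is a {\em wall site}
if it is within distance $r_0+1$ of a face of a cell. Otherwise it is
an {\em inner site}. For a finite set $\Omega$ of cells, $H^\Omega$
denotes the operator in $L^2(\R^d)$ obtained from $H$ by setting
$\omega_j=1$ at all inner sites outside $Q_\Omega$.

\begin{thm}\label{thm:fixed}
Let $H$ satisfy $\cA$. There are $\ell$, $L_0$ and
$\gamma,c_0\in(0,1)$ such that the following holds for every finite
$\Omega$.
\begin{enumerate}
\item The spectrum of $H^\Omega$ below $4\gamma$ consists of at most
$|\Omega|$ eigenvalues, counted with multiplicity.
\item Let $|E|\le2\gamma$, let $x$ be a cell and let $L\ge L_0$ be an
integer. With probability at least $1-\e^{-c_0L}$, we have
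$E\notin\sigma(H^\Omega)$ and there is a set
$\cR\subset\{1,\dots,5L\}$, omitting at most $L/4$ of these integers,
such that for $r,r'\in\cR$
\begin{equation}\label{eq:regular}
 \norm{\1_{[r]}(H^\Omega-E)^{-1}\1_{[r']}}\ <\
 \begin{cases}\e^{\sqrt L}&\text{always},\\
 \e^{-c_0L}&\text{if }|r-r'|\ge L.\end{cases}
\end{equation}
\end{enumerate}
\end{thm}

When the event in (2) occurs we call $E$ {\em regular} (at $x$, on
scale $L$). A subset of $\{1,\dots,5L\}$ which omits at most $L/4$
integers is called {\em ample}. Theorem~\ref{thm:main} will be deduced
from Theorem~\ref{thm:fixed} without a Wegner estimate.

\subsection{Application to lattice operators}

The same proof works in $\ell^2(\Z^d)$, with $-\Delta\ge0$ the graph
Laplacian.

\begin{thm}\label{thm:lattice}
Let $(Hf)(j)=(-\Delta f)(j)+\lambda\omega_jf(j)$, where $d\ge1$,
$\lambda>0$, and the couplings satisfy $\cA3$. There are $E_1,\mu>0$
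and $C<\infty$ such that, with $I=[0,E_1]$,
\[
 \E\Big(\sup_{|g|\le1}|\ip{\delta_i}{g(H)P_I(H)\delta_j}|\Big)
 \le C\e^{-\mu|i-j|}.
\]
If the couplings are identically distributed, there is also
$\varsigma>0$ such that the density of states measure gives mass at
most $Ct^\varsigma$ to $(E-t,E+t)$, for all $E\in I$ and $t>0$.
\end{thm}

\subsection{Relation with earlier work}

For regular distributions, bounds like \eqref{eq:main} come from the
fractional moment method, see \cite{AM,A} for the lattice and
\cite{AENSS} for the continuum. The multiscale analysis of \cite{FS},
in the bootstrap form of \cite{GK1}, gives $\exp(-|p-q|^\zeta)$ for
every $\zeta<1$, and also needs regularity. In one dimension transfer
matrices can handle singular laws \cite{CKM}, and exponential decay in
the mean on $\Z$ is proved in \cite{GZ}.

For $d\ge2$, Bourgain and Kenig \cite{BK} proved spectral localization
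at the bottom of the spectrum for the continuum Bernoulli model. The
result closest to Theorem~\ref{thm:main} is that of Germinet and Klein
\cite{GK2}, who treat all non-degenerate laws of bounded support. Their
exceptional events on scale $L$ have probability at most $L^{-p_0d}$
with $p_0<3/8$. They obtain almost sure stretched exponential decay of
the correlator. In the mean, they bound the $s$-th power of the
transport moment of order $bd$ for $s<p_0/(b+1/2)$.

On the lattice, Bernoulli localization near the edge was proved by Ding
and Smart \cite{DS} for $d=2$, by Li and Zhang \cite{LZ} for $d=3$, and
recently by Li, Liu and Zhang \cite{LLZ} in every dimension. Hurtado
\cite{Hu1,Hu2} allowed non-identical laws for $d=2,3$. The averaged
dynamical bounds in \cite{RZ,LLZ} have the same form as those of
\cite{GK2}. All these proofs rest on quantitative unique continuation
estimates with sufficiently good exponents. We use only a crude and
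elementary estimate of that kind. For the integrated density of states
of the lattice model, the general bound is log-H\"older continuity
\cite{CS}.

We should also say what is not covered. Like \cite{AENSS}, and unlike
\cite{BK,GK2}, we assume in the continuum that the bumps cover space.
We treat only the bottom of the spectrum. The criteria of \cite{AENSS}
apply in other regimes as well, and they allow magnetic fields and some
dependence among the couplings.

Several ideas below are borrowed. The wall sites are a version of the
free sites of \cite{B,BK}. Grouping resonances into clusters goes back
to \cite{FS}. Lowering the number of resonant directions step by step
occurs in \cite{BK,DS}, and in Imbrie's work on discrete laws with many
values \cite{Im}, which also uses growing blocks and the influence of
the sites around them. The normalization in Appendix~\ref{app:ball} is
of the type used in \cite{Fo,Gu}. Comparing two distant boxes is
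standard \cite{vDK}, and covering bad energies by few intervals is used,
together with a Wegner estimate, in \cite{ETV,Ch}.

\subsection{Assumptions and conventions}\label{sec:assumptions}

Condition $\cA$ consists of the following.
\begin{enumerate}
\item[$\cA1$] $V_0$ is real, bounded and $\Z^d$-periodic, and
$\inf\sigma(H_0)=0$.
\item[$\cA2$] The $u_j$ are measurable, $0\le u_j\le u_+$, and
$u_j(q)=0$ for $|q-j|>r_0$. Moreover $\sum_ju_j\ge u_->0$.
\item[$\cA3$] The $\omega_j$ are independent, take values in $[0,1]$,
and have variance at least $\sigma^2>0$.
\end{enumerate}

Constants $C,c>0$ depend only on $d$, $V_0$, $u_\pm$, $r_0$ and
$\sigma$, and $\ell$ is taken large in terms of these. In
Sections~\ref{sec:corr}, \ref{sec:prooffixed} and \ref{sec:dos}, $\ell$
has been fixed. There the constants may depend on $\ell$ too, and $L$
is large in terms of $\ell$. No constant depends on $\Omega$ or $E$.

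\subsection{Outline}

Section~\ref{sec:corr} derives Theorem~\ref{thm:main} from
Theorem~\ref{thm:fixed}. Section~\ref{sec:blocks} analyzes a single
growing region. Section~\ref{sec:growth} controls all the regions
together and proves Theorem~\ref{thm:fixed}. The lattice is treated in
Section~\ref{sec:lattice}. Appendix~\ref{app:tech} contains standard
facts on cutoff functions and unique continuation, and
Appendix~\ref{app:ball} contains the small-ball bound.

\section{From fixed-energy bounds to eigenfunction correlators}
\label{sec:corr}

In this section we assume Theorem~\ref{thm:fixed}, and put
$\delta=\e^{-c_0L/4}$. Let $\theta_r=\theta_{\Lambda_{r-1}(x)}$ be the
cutoff of Appendix~\ref{app:tech}. It equals one on
$Q_{\Lambda_{r-1}(x)}$ and vanishes outside $Q_{\Lambda_r(x)}$. If
$(H^\Omega-E)f=0$ on $Q_{\Lambda_r(x)}$, then by \eqref{eq:cacc} the
function
\begin{equation}\label{eq:comm}
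 (H^\Omega-E)\theta_rf=[-\Delta,\theta_r]f
 \ \text{ is supported in $Q_{\Sigma_r}$ and has norm at most }
 C\norm{\1_{[r]}f}.
\end{equation}

\subsection{Two distant boxes}

We say that a function $\psi$ {\em grows away from} $x$ if, for some
ample set $\cR$,
\begin{equation}\label{eq:grows}
 \norm{\1_{[r]}\psi}\le C_1\delta\norm{\1_{[r']}\psi}
 \qquad(r,r'\in\cR,\ r'\ge r+L).
\end{equation}
The constant $C_1$ is fixed in the next proof.

\begin{lem}\label{lem:twobox}
Let $|x-y|>12L$. With probability at least $1-\e^{-c_0L/3}$, every
eigenfunction of $H^\Omega$ with eigenvalue in $[0,\gamma]$ grows away
from $x$ or grows away from $y$.
\end{lem}

\begin{proof}
Let $H^x$ be the operator $H^{\Omega\cap\Lambda_{6L}(x)}$, formed with
the given couplings in $Q_{\Lambda_{6L}(x)}$ and with independent
copies elsewhere. Define $H^y$ likewise, with other copies. These two
operators are independent, Theorem~\ref{thm:fixed} applies to each, and
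$H^x$ agrees with $H^\Omega$ on $Q_{\Lambda_{5L}(x)}$.

Write $(H^x-E)^{-1}=G_1(E)+G_2(E)$, where $G_1$ is the contribution of
the eigenvalues below $2\gamma$. The rank of $G_1$ is at most $CL^d$.
On $[0,\gamma]$ the operator $G_2$ and its derivative are bounded by
$C$. Between consecutive poles $G_1$ is operator increasing, and
$t_r(E)=\Tr\1_{[r]}G_1(E)\1_{[r]}$ is strictly increasing or
identically zero.

Cut $[0,\gamma]$ at its endpoints, at the poles, at the points of
$\delta\Z$, and at the points where some $t_r\not\equiv0$, $r\le5L$,
takes a value in $\delta\Z\cap[-\delta^{-1},\delta^{-1}]$. There are at
most $CL^{d+1}\delta^{-2}$ cut points. These points, and the open
intervals between them, are called the $x$-{\em pieces}.

Suppose that an $x$-piece contains an energy $E_*$ which is regular for
$H^x$, with set $\cR$, and let $E$ lie in the same piece. For
$r\in\cR$ we have
$|t_r(E_*)|\le CL^d\e^{\sqrt L}<\delta^{-1}-\delta$, and hence
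$|t_r(E)-t_r(E_*)|\le\delta$. Since $G_1(E)-G_1(E_*)$ is semidefinite,
it follows that
$\norm{\1_{[r]}(G_1(E)-G_1(E_*))\1_{[r']}}\le\delta$ for $r,r'\in\cR$.
Therefore
\[
 \norm{\1_{[r]}(H^x-E)^{-1}\1_{[r']}}\le C\delta
 \qquad(r,r'\in\cR,\ r'\ge r+L).
\]
If $H^\Omega\psi=E\psi$, then
$\theta_{r'}\psi=(H^x-E)^{-1}[-\Delta,\theta_{r'}]\psi$, and
\eqref{eq:comm} gives \eqref{eq:grows} with a suitable $C_1$.

So if the conclusion of the lemma fails, an $x$-piece with no regular
energy of $H^x$ meets a $y$-piece with no regular energy of $H^y$.
Regularity is an open condition on $E$, so the closures of these pieces
contain no regular energies either. When two closed intervals meet, one
of them contains an endpoint of the other. Thus a cut point of $H^x$ is
not regular for $H^y$, or the other way around. By independence this
has probability at most
$CL^{d+1}\delta^{-2}\e^{-c_0L}\le\e^{-c_0L/3}$.
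\end{proof}

\subsection{Growing eigenfunctions are small at the center}

An eigenfunction which obeys \eqref{eq:grows} is small on a sphere
around $x$, but it could still be large inside that sphere. We show
that its eigenvalue would then be determined, very accurately, by the
couplings near $x$. The fixed-energy bound can then be applied further
out.

\begin{lem}\label{lem:center}
With probability at least $1-\e^{-c_0L/2}$, every normalized
eigenfunction $\psi$ of $H^\Omega$ which has its eigenvalue in
$[0,\gamma]$ and grows away from $x$ satisfies
$\norm{\1_x\psi}\le\delta^{1/2}$.
\end{lem}

\begin{proof}
{\em Step 1: a short list of energies.} Let $1\le r\le L$, let
$\xi\in[\e^{-L^3},\delta^{1/2}]$ be an integer power of $2$, and put
$t=L^{d+1}\xi$. Let $\cE(r,\xi)$ be the set of $E\in[0,\gamma]$ for
which some $f\in H^2(\R^d)$ satisfies
\[
 (H^\Omega-E)f=0\text{ on }Q_{\Lambda_r(x)},\qquad
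 \norm{\theta_rf}=1,\qquad \norm{\1_{[r]}f}^2\le\xi .
\]
We claim that a $t$-separated subset of $\cE(r,\xi)$ has at most $CL^d$
elements.

By \eqref{eq:comm}, $\norm{\nabla(\theta_rf)}\le C$. Let $\Pi$ project
onto the functions on $Q_{\Lambda_L(x)}$ which are constant on the
cubes of a fine grid. For a fixed small mesh, the Poincar\'e inequality
gives $\norm{\Pi\theta_rf}^2\ge1/2$, and $\Pi$ has rank $n\le CL^d$. If
$f,f'$ belong to the energies $E,E'$, then \eqref{eq:comm} and the
symmetry of $H^\Omega$ give
\[
 |E-E'|\,|\ip{\theta_rf}{\theta_rf'}|\le C\xi .
\]
Suppose there were $4n+1$ energies separated by $t$. The Gram matrix of
their functions $\theta_rf_i$ would have norm at most
$1+CnL^{-d-1}\le2$. Then
$(4n+1)/2\le\sum_i\norm{\Pi\theta_rf_i}^2\le2n$, which is false. This
proves the claim.

The sets $\cE(r,\xi)$ depend only on the couplings in
$Q_{\Lambda_{L+1}(x)}$. Condition on these, and choose maximal
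$t$-separated subsets $\cN(r,\xi)$. Let $H'$ be $H^\Omega$ with the
same couplings replaced by independent copies. The conditional law of
$H'$ is the original law of $H^\Omega$, and the two operators agree
outside $Q_{\Lambda_{L+2}(x)}$.

For $E'\in\cN(r,\xi)$, Theorem~\ref{thm:fixed}, Fubini's theorem and
Markov's inequality show that, with probability at least
$1-2\e^{-c_0L}$, the regular energies of $H'$ fill at least half of
$[E'-t,E'+t]$. There are at most $CL^{d+4}$ triples $(r,\xi,E')$. We
may therefore assume that this holds for all of them.

{\em Step 2: a bound at a complex energy.} Let $\psi$ be as in the
statement, with eigenvalue $E$ and ample set $\cR$, and suppose that
$\norm{\1_x\psi}>\delta^{1/2}$. Choose $r_1\in\cR$ with $r_1\le L$. The
ratio $\norm{\1_{[r_1]}\psi}^2/\norm{\theta_{r_1}\psi}^2$ is at most
$C_1^2\delta$ by \eqref{eq:grows}, and at least $\e^{-CL^2}$ by
\eqref{eq:uc}. It thus lies in $(\xi/2,\xi]$ for one of the values
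$\xi$ of Step~1. Then $E\in\cE(r_1,\xi)$, so $|E-E'|\le t$ for some
$E'\in\cN(r_1,\xi)$. Put $z=E'+\im t$.

Any two ample sets have common elements in $(2L,3L]$ and in $(4L,5L]$.
By the pigeonhole principle there are $r_2\in\cR\cap(2L,3L]$ and
$r_3\in\cR\cap(4L,5L]$ such that, with
$\chi=\1_{[r_2]}+\1_{[r_3]}$,
\[
 \norm{\chi(H'-E'')^{-1}\chi}\le B:=2\e^{\sqrt L}
\]
for all $E''$ in a subset of $[E'-t,E'+t]\setminus\sigma(H')$ of
measure at least $t/L^2$.

For a unit vector $f$ let $h(\zeta)=\ip{\chi f}{(H'-\zeta)^{-1}\chi f}$.
In the upper half plane, $\Im\big(-(h+\im B)^{-1}\big)$ is a bounded
non-negative harmonic function. On the subset just found its boundary
values are at least $1/(2B)$, and the Poisson kernel at $z$ is at least
$1/(2\pi t)$. Hence $|h(z)|\le|h(z)+\im B|\le4\pi L^2B$. The norm of an
operator is at most twice its numerical radius, and so
\begin{equation}\label{eq:complex}
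 \norm{\chi(H'-z)^{-1}\chi}\le\e^{2\sqrt L},\qquad
 \norm{\chi(H'-z)^{-1}}^2\le\e^{2\sqrt L}/t .
\end{equation}
The second bound follows from the first because
$t(H'-z)^{-1}(H'-\bar z)^{-1}=\Im(H'-z)^{-1}$.

{\em Step 3: the contradiction.} We have
\[
 (H'-z)(1-\theta_{r_2})\psi
 =-[-\Delta,\theta_{r_2}]\psi+(E-z)(1-\theta_{r_2})\psi .
\]
By \eqref{eq:comm} and \eqref{eq:complex},
\[
 \norm{\1_{[r_3]}\psi}\le C\e^{2\sqrt L}\norm{\1_{[r_2]}\psi}
 +2\e^{\sqrt L}t^{1/2}.
\]
By \eqref{eq:grows} the first term on the right is at most half of the
left side. Using \eqref{eq:grows} once more, we get
\[
 (\xi\delta/2)^{1/2}\le\norm{\1_{[r_1]}\psi}
 \le C_1\delta\norm{\1_{[r_3]}\psi}
 \le4C_1\delta\,\e^{\sqrt L}L^{(d+1)/2}\xi^{1/2}.
\]
The factor $\xi^{1/2}$ cancels, and what remains is false for large $L$.
\end{proof}

\subsection{Infinite volume\textemdash proof of Theorem~\ref{thm:main}}

Let $x,v$ be distant cells, and apply the two lemmas with
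$L=\lfloor|x-v|/13\rfloor$. For some $\nu>0$, with probability at least
$1-\e^{-\nu|x-v|}$, all normalized eigenfunctions of $H^\Omega$ with
eigenvalues in $[0,\gamma]$ satisfy
\begin{equation}\label{eq:min}
 \min\{\norm{\1_x\psi},\norm{\1_v\psi}\}\le\e^{-\nu|x-v|}.
\end{equation}

Let $(\psi_n)$ be an orthonormal eigenbasis of the range of
$P_{[0,\gamma]}(H^\Omega)$. By \eqref{eq:trace},
$\sum_n\norm{\1_v\psi_n}^2\le C$ for each $v$. Hence
\[
 Y^\Omega(x,y):=\sup_{|g|\le1}
 \norm{\1_xg(H^\Omega)P_{[0,\gamma]}(H^\Omega)\1_y}
 \le\sum_n\norm{\1_x\psi_n}\norm{\1_y\psi_n}\le C .
\]
Let $|x-y|$ be large, and put
$D(v)=\max\{|v-x|,|v-y|\}\ge|x-y|/2$. Outside an event of probability
at most $\sum_v\e^{-\nu D(v)}$, the bound \eqref{eq:min} holds for
every $v$ paired with the farther of $x$ and $y$.

Since $\sum_vD(v)^{-2d}<1$, each $\psi_n$ has a cell $v$ with
$\norm{\1_v\psi_n}\ge D(v)^{-d}>\e^{-\nu D(v)}$. For this cell,
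\eqref{eq:min} gives
$\norm{\1_x\psi_n}\norm{\1_y\psi_n}\le\e^{-\nu D(v)}$. A given $v$
serves at most $CD(v)^{2d}$ eigenfunctions. Therefore
\[
 \E\,Y^\Omega(x,y)\le C\sum_vD(v)^{2d}\e^{-\nu D(v)}
 \le C\e^{-\nu|x-y|/3}.
\]
After enlarging $C$, the last bound holds for all $x,y$.

As $\Omega\uparrow\Z^d$, $H^\Omega$ converges to $H$ in the strong
resolvent sense. So
$\norm{\1_xg(H)\1_y}\le\liminf Y^\Omega(x,y)$ for all
$g\in C_c((-\infty,\gamma))$ with $|g|\le1$. The same quantity then
bounds the total variation on $(-\infty,\gamma)$ of the spectral
measure of $\1_xf,\1_yf'$, for any unit vectors $f,f'$. It therefore
bounds $\norm{\1_xg(H)P_{[0,\gamma/2]}(H)\1_y}$ for all Borel
$|g|\le1$. Fatou's lemma gives \eqref{eq:main} with $E_1=\gamma/2$ and
$\mu=\nu/(3\ell)$. \qed

\section{Screening of resonances}\label{sec:blocks}

\subsection{An operator with a gap}

Let $Q_v'$ be the cube of side $\ell/2$ concentric with $Q_v$, and let
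$W$ be the random potential of $H^\Omega$. On $Q_v'$ it involves only
inner sites of $Q_v$. Call the cell $v$ {\em bad} if
\[
 \int_{Q_v'}W<\tfrac12\sigma^2u_-|Q_v'| .
\]
The set $\cB$ of bad cells is contained in $\Omega$, and different
cells are bad independently. Since $\E\omega_j\ge\sigma^2$, Hoeffding's
inequality gives
\begin{equation}\label{eq:bad}
 \Pr(v\in\cB)\le\e^{-c\ell^d}.
\end{equation}

For the rest of this section the inner couplings are fixed. We write
$H^\Omega_\eta$ for the operator in which the wall couplings are given
arbitrary values $\eta_j\in[0,1]$.

Let $\varphi$ be the positive periodic solution of $H_0\varphi=0$
\cite[Section~XIII.16]{RS}. It is bounded above and away from zero.
Define
\[
 e_v=\ell^{-1-d/2}\varphi^{-1}\1_{Q_v'},\qquad
 bh=\sum_{v\in\cB}h_ve_v\quad(h\in\C^{\cB}),\qquad
 \hH_\eta=H^\Omega_\eta+bb^* .
\]

Let $\cD f=(f,\nabla f)$, a map from $H^1(\R^d)$ to
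$L^2(\R^d;\C^{d+1})$. For a bounded operator
$T:H^{-1}(\R^d)\to H^1(\R^d)$ we put
\[
 |T|(v,v')=\norm{\1_v\cD T\cD^*\1_{v'}} .
\]
This kernel dominates $\norm{\1_vT\1_{v'}}$, and it is symmetric when
$T$ is.

\begin{lem}\label{lem:gap}
There are constants $a,c,C>0$ such that, with $\gamma=c\ell^{-2}$, we
have $\hH_\eta\ge4\gamma$ for all $\eta$. For $|E|\le2\gamma$ the
resolvent $\hG_\eta=(\hH_\eta-E)^{-1}$ obeys
\begin{equation}\label{eq:CT}
 |\hG_\eta|(v,v')\le C\ell^2\e^{-3a|v-v'|}.
\end{equation}
\end{lem}

\begin{proof}
For $f=\varphi g$ we have $\ip f{H_0f}=\int\varphi^2|\nabla g|^2$. If
$\nu$ is a probability measure on $Q_v$ with density at most
$C\ell^{-d}$, the Poincar\'e inequality gives
\[
 \ell^{-2}\int_{Q_v}|g|^2\le C\int_{Q_v}|\nabla g|^2
 +C\ell^{d-2}\Big|\int g\,d\nu\Big|^2 .
\]
If $v$ is bad, take $\nu$ uniform on $Q_v'$. The last term is then at
most $C|\ip{e_v}f|^2$. Otherwise take $\nu$ proportional to
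$W\1_{Q_v'}$, and the last term is at most $C\int_{Q_v'}W|f|^2$.
Summing over $v$ gives the gap. Since also $\hH_\eta\ge-\Delta-C$, we
obtain $\hH_\eta-E\ge c\ell^{-2}(1-\Delta)$.

The decay is a Combes--Thomas bound. Let
$\phi(q)=3a\min\{\dist(q,Q_{v'})/\ell,|v-v'|\}$ with $a\le1$. Then
$|\nabla\phi|\le3a/\ell$, the oscillation of $\phi$ on a cell is at
most $3a$, and the vectors $e_{v''}$ have disjoint supports and norms
at most $C/\ell$. So conjugation by $\e^\phi$ changes the real part of
the form of $\hH_\eta-E$ by at most $Ca\ell^{-2}\norm f^2$. For small
$a$, the Lax--Milgram lemma bounds $\e^\phi\hG_\eta\e^{-\phi}$ from
$H^{-1}$ to $H^1$ by $C\ell^2$. This gives \eqref{eq:CT}.
\end{proof}

The rank of $bb^*$ is at most $|\Omega|$, so part (1) of
Theorem~\ref{thm:fixed} follows. From now on $|E|\le2\gamma$ is fixed.

\subsection{Screened blocks}

We shall remove $bb^*$ a few directions at a time. For a subspace
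$V\subset\C^\cB$, let $b_V$ be the restriction of $b$ to $V$.

A {\em block} is a finite non-empty set $P$ of cells, together with a
subspace $R_P\subset\C^{\cB\cap P}$ of removed directions. It is
{\em complete} if $R_P=\C^{\cB\cap P}$. A {\em family} $\cP$ is a
finite collection of blocks at mutual distances greater than $\ell$. We
write $S$ for the union of its blocks, and put
\[
 H^\cP_\eta=\hH_\eta-\sum_{P\in\cP}b_{R_P}b_{R_P}^*,\qquad
 G^\cP_\eta=(H^\cP_\eta-E)^{-1}.
\]
Let $\rho_\cP$ be the largest pseudometric on $\Z^d$ which is at most
$|v-v'|$ and vanishes when $v,v'$ lie in the same block. Set
\[
 \norm T_\cP=\sup_{v\notin S}\sum_{v'\notin S}
 \e^{a\rho_\cP(v,v')}\,|T|(v,v').
\]
For symmetric $T$ this also bounds the weighted column sums. For a
family with one block we write $P$ in place of $\{P\}$. By
\eqref{eq:CT}, $\|\hG_\eta\|_\cP\le C\ell^2$.

A site $j$ {\em touches} the cell $v$ if $Q_v$ contains a point within
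distance $r_0$ of $j$. Each cell is touched by at most $C\ell^d$ sites,
and the cells touched by one site are within distance one of each
other. Let $J(A)$ be the set of wall sites which touch a cell of $A$.
We call $\eta$ {\em compatible with} $A$ if $\eta_j=\omega_j$ for all
$j\in J(A)$.

\begin{defn}
A block $P$ is {\em screened} if, for every $\eta$ compatible with $P$,
the resolvent $G^P_\eta$ exists and
$\|G^P_\eta-\hG_\eta\|_P\le1/\ell$.
\end{defn}

Nothing is required of the size of $G^P_\eta$ inside $P$.

The cutoffs $\theta_A$ of Appendix~\ref{app:tech} are constant on each
$Q_v'$, so they commute with $bb^*$. If $\theta_A$ is constant on each
block of $\cP$, then by \eqref{eq:m}
\begin{equation}\label{eq:commP}
 [H^\cP_\eta,\theta_A]=[\hH_\eta,\theta_A]=\cD^*m_A .
\end{equation}
Here $m_A$ is multiplication by a bounded vector function supported in
$\Gamma_A\subset Q_{\partial A}$.

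\begin{lem}\label{lem:glue}
Let $\cP$ be a family of screened blocks, and let $\eta$ be compatible
with $S$.
\begin{enumerate}
\item $G^\cP_\eta$ exists and $\|G^\cP_\eta\|_\cP\le C\ell^2$.
\item If $P'\supset S^{+\ell}$ is finite, then
$\|G^\cP_\eta-\hG_\eta\|_{P'}\le1/(2\ell)$. In particular $P'$, with
the subspace $\bigoplus_{P\in\cP}R_P$, is a screened block.
\end{enumerate}
\end{lem}

\begin{proof}
We omit $\eta$. Put
\[
 G_0=\hG+\sum_P\theta_P(G^P-\hG),\qquad U=\sum_Pm_P(G^P-\hG).
\]
We have $(H^P-E)(G^P-\hG)=b_{R_P}b_{R_P}^*\hG$, and $\theta_P$ vanishes
on the other blocks. So \eqref{eq:commP} gives
$(H^\cP-E)G_0=1+\cD^*U$.

Each cell lies in at most one of the sets $\partial P$, and
$\rho_\cP\le\rho_P$. Hence $\norm{G_0}_\cP\le C\ell^2$ and
\[
 \sup_v\sum_{v'\notin S}\e^{a\rho_\cP(v,v')}\norm{\1_vU\cD^*\1_{v'}}
 \le C/\ell\le1/2 .
\]
The functions in the range of $U$ are supported in the finitely many
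cells of $\partial S$, and these lie outside $S$. Therefore
$\sum_k(-\cD^*U)^k$ converges in norm, and $G_0\sum_k(-\cD^*U)^k$ is a
right inverse of $H^\cP-E$. By self-adjointness it is the inverse.
Weighted row sums are submultiplicative, which proves (1).

Let $T=G^\cP-\hG$. The functions in the range of $(\hH-E)T$ are
supported in $Q_S$. Thus $(1-\theta_S)T=-\hG\cD^*m_ST$, and for
$v,v'\notin P'$
\[
 |T|(v,v')\le C\sum_{v''\in\partial S}|\hG|(v,v'')\,|T|(v'',v').
\]
Here $|v-v''|\ge\ell$ and
$\rho_{P'}(v,v')\le|v-v''|+\rho_\cP(v'',v')$. By \eqref{eq:CT} and (1),
$\norm T_{P'}\le C\ell^4\e^{-a\ell}\le1/(2\ell)$.
\end{proof}

\subsection{Removing a fraction of the remaining directions}

Set
\begin{equation}\label{eq:constants}
 K=\ell^{2d+5},\qquad\kappa=K^{-16},\qquad\eps=\e^{-a\ell}.
\end{equation}

\begin{prop}\label{prop:release}
Fix the inner couplings, a family $\cP$, and values of $\omega_j$,
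$j\in J(S)$, for which all its blocks are screened. Let
$X_0\subset\dots\subset X_w$ be sets of cells, with $|X_w|\le N$, such
that
\begin{enumerate}
\item[(i)] $X_0$ is a union of blocks, $X_i^{+\ell}\subset X_{i+1}$ for
$i<w$, and $\cB\cap X_w^{+\ell}\subset S\subset X_w$;
\item[(ii)] for each $i$, every block is contained in $X_i$ or is at
distance greater than $2\ell$ from it;
\item[(iii)] the blocks outside $X_0$ are complete.
\end{enumerate}
Let $\cZ$ be the orthogonal complement of $\bigoplus_PR_P$ in
$\C^{\cB\cap S}$, and suppose that $n=\dim\cZ\ge1$.

Then there is an event, determined by the couplings in
$J(X_w)\setminus J(S)$ and of probability at least
\[
 1-\e^{-\kappa(w-w_0)/2},\qquad w_0\le C\log(\ell N),
\]
on which the following holds. There is a subspace $V\subset\cZ$,
determined by the same couplings, such that $\dim V\ge\kappa n$ and the
block $X_w^{+\ell}$ with the subspace $V\oplus\bigoplus_PR_P$ is
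screened.
\end{prop}

\begin{proof}
Let $J_i$ be the set of wall sites not in $J(S\cup X_i)$. For $\eta$
compatible with $S$ write $G_\eta=G^\cP_\eta$, and define operators on
$\cZ$ by
\[
 F(\eta)=1-b_\cZ^*G_\eta b_\cZ,\qquad
 A_j(\eta)=b_\cZ^*G_\eta u_jG_\eta b_\cZ,\qquad
 M_i(\eta)=\sum_{j\in J_i}A_j(\eta).
\]
Then $\partial F/\partial\eta_j=A_j\ge0$ for $j\in J_0$. For $h\in\cZ$
put $f_\eta=G_\eta bh$, so that
$\ip h{A_j(\eta)h}=\|u_j^{1/2}f_\eta\|^2$. By (iii), $bh$ is supported
in $Q_{X_0}$.

By a $k$-{\em kernel} we mean a non-negative kernel whose row and
column sums are at most $k$. If $0\le x_j\le\sum_{j'}t(j,j')y_{j'}$
with a $k$-kernel $t$, then $x_j^2\le\sum_{j'}kt(j,j')y_{j'}^2$, and
$kt$ is a $k^2$-kernel. We now verify the hypotheses of
Lemma~\ref{lem:ball}.

{\em Step 1: comparison of configurations.} Let $\eta$ and $\eta'$
differ only in $Y\subset J_0$. Then
\[
 f_\eta=f_{\eta'}+G_\eta\sum_{j'\in Y}(\eta'_{j'}-\eta_{j'})u_{j'}f_{\eta'} .
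\]
Sites of $J_0$ touch only cells outside $S$. By Lemma~\ref{lem:glue},
$\delta_{jj'}+\|u_j^{1/2}G_\eta u_{j'}^{1/2}\|$ is a
$C\ell^{d+2}$-kernel on $J_0$. So there is a $K$-kernel $t_\eta$, not
depending on $\eta'$ or $Y$, with
\begin{equation}\label{eq:compare}
 A_j(\eta)\le\sum_{j'\in Y}t_\eta(j,j')A_{j'}(\eta')\qquad(j\in Y).
\end{equation}
This is (B1).

{\em Step 2: decay across a layer.} Let $A=X_i^{+2}$. By (ii),
$\theta_A$ is constant on each block and $\partial A$ is disjoint from
$S$. From \eqref{eq:commP} we get
$(1-\theta_A)f_\eta=-G_\eta\cD^*m_Af_\eta$. Hence, for
$v\notin X_i^{+3}$,
\begin{equation}\label{eq:poisson}
 \norm{\1_v\cD f_\eta}\le C\sum_{v'\in\partial A}|G_\eta|(v,v')\,
 \norm{f_\eta}_{L^2(\Gamma_A\cap Q_{v'})} .
\end{equation}
A site whose bump meets $\Gamma_A$ is a wall site, and it touches only
cells at distance $2$, $3$ or $4$ from $X_i$. It thus belongs to $J_i$.
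The covering condition in $\cA2$ now gives
\begin{equation}\label{eq:cover}
 u_-\norm{f_\eta}^2_{L^2(\Gamma_A\cap Q_{v'})}\le
 \sum_{j'\in J_i\text{ touching }v'}\|u_{j'}^{1/2}f_\eta\|^2
 \le\ip h{M_i(\eta)h}.
\end{equation}

Let $i<w$ and $j\in J_{i+1}$. The cells $v$ touched by $j$ lie outside
$S\cup X_i^{+\ell}$. The function $\min\{\dist(\cdot,X_i),2\ell\}$ is
constant on each block, so $\rho_\cP(v,v')\ge\ell-3$ for
$v'\in\partial A$. By \eqref{eq:poisson}, \eqref{eq:cover} and
Lemma~\ref{lem:glue}, the numbers $\|u_j^{1/2}f_\eta\|$, $j\in J_{i+1}$,
are bounded in terms of those with $j\in J_i$ through a
$C\ell^{d+2}\e^{-a\ell}$-kernel which does not depend on $h$. Squaring
gives (B2).

{\em Step 3: no common null vector.} Suppose that
$F(\eta)h=M_w(\eta)h=0$. The first equation says $h=b_\cZ^*f_\eta$, so
\[
 (H^\cP_\eta-b_\cZ b_\cZ^*-E)f_\eta=0 .
\]
By \eqref{eq:cover}, the second says that $f_\eta=0$ on $\Gamma_A$,
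where $A=X_w^{+2}$. Then $\theta_Af_\eta$ solves the same equation. On
its support all the rank one terms have been removed, by (i). So
$(H^\Omega_\eta-E)\theta_Af_\eta=0$, and $\theta_Af_\eta=0$ by
\eqref{eq:carleman}. It follows that $h=b_\cZ^*f_\eta=0$. This is (B3).

{\em Step 4: choice of $V$.} Let $\eta^0$ equal $\omega$ outside $J_w$
and $0$ on $J_w$. Apply Lemma~\ref{lem:ball} to $F(\eta^0)$, as a
function of the couplings in $J_0\setminus J_w=J(X_w)\setminus J(S)$,
with $N'=C\ell^dN$ and $\Xi=K\ell^6N^2$.

Our event is that at least one of the two matrices
$\pm F(\eta^0)-\Xi M_w(\eta^0)$ has at least $\kappa n$ positive
eigenvalues. If it fails, the intersection of their non-positive
spectral subspaces has codimension less than $2\kappa n$. The lemma
therefore gives the stated probability. On the event, fix such a sign
and let $V$ be the positive spectral subspace.

Let $\eta$ be compatible with $X_w$. By \eqref{eq:compare} with
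$Y=J_w$, we have $M_w\le KM_w(\eta^0)$ on the segment from $\eta^0$ to
$\eta$. Integration gives $0\le F(\eta)-F(\eta^0)\le KM_w(\eta^0)$. As
quadratic forms on $V\setminus\{0\}$, therefore,
\begin{equation}\label{eq:dominate}
 \pm F(\eta)>\tfrac12\Xi M_w(\eta^0)\ge\tfrac12\ell^6N^2M_w(\eta).
\end{equation}

{\em Step 5: the new block is screened.} Let $P'=X_w^{+\ell}$ carry the
subspace $V\oplus\bigoplus_PR_P$. By \eqref{eq:dominate} the
compression $F_V$ of $F(\eta)$ to $V$ is definite. Hence $G^{P'}_\eta$
exists, and
\[
 G^{P'}_\eta=G_\eta+T,\qquad T=G_\eta b_VF_V^{-1}b_V^*G_\eta .
\]
With $A=X_w^{+2}$, put $\beta(v)=\sum_{v'\in\partial A}|G_\eta|(v,v')$.
For $v\notin P'$, \eqref{eq:poisson} and \eqref{eq:cover} give
$\norm{\1_v\cD G_\eta bh}\le C\beta(v)\ip h{M_w(\eta)h}^{1/2}$. With
\eqref{eq:dominate}, this yields
\[
 |T|(v,v')\le C\ell^{-6}N^{-2}\beta(v)\beta(v')\qquad(v,v'\notin P').
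\]
Since $S\cup\partial A\subset P'$, we have
$\dist(v,P')\le\rho_\cP(v,v')$ for $v'\in\partial A$. Also
$|\partial A|\le7^dN$. So by Lemma~\ref{lem:glue}
\[
 \sum_{v\notin P'}\e^{a\dist(v,P')}\beta(v)\le C\ell^2N .
\]
Finally $\rho_{P'}(v,v')\le\dist(v,P')+\dist(v',P')$. Thus
$\norm T_{P'}\le C\ell^{-2}\le1/(2\ell)$. Together with
Lemma~\ref{lem:glue}(2), this shows that $P'$ is screened.
\end{proof}

\section{Growth of the screened regions}\label{sec:growth}

\subsection{The procedure}

The {\em clusters} of a set of cells are its components when cells at
distance at most $2\ell$ are regarded as neighbors. The {\em size} of a
cluster $X$ is $1+\diam X$. We construct a sequence of families of
screened blocks. At every stage $\cB\subset S$, each block lies within
one cluster of $S$, and the couplings inspected so far are the inner
ones and those in $J(S)$. Given the past, the other couplings are
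independent and have their original laws.

The {\em defect} of a cluster is the sum of $|\cB\cap P|-\dim R_P$ over
its blocks. A cluster with defect zero is called complete. At the
start, the blocks are the clusters of $\cB$, with $R_P=\{0\}$. They are
screened, because $G^P_\eta=\hG_\eta$.

A {\em step} on a cluster $X$ replaces its blocks by the single block
$X^{+\ell}$, which carries the direct sum of their subspaces. This
block is screened by Lemma~\ref{lem:glue}, and its distance from the
other blocks exceeds $\ell$. The {\em successor} of $X$ is the new
cluster containing it. It is the union of $X^{+\ell}$ and the old
clusters within distance $2\ell$ of $X^{+\ell}$.

We work in {\em phases} $k=0,1,2,\dots$. During phase $k$ every
incomplete cluster has at least $2^k$ cells. As long as some incomplete
cluster has fewer than $2^{k+1}$ cells, we pick one by a fixed rule and
perform a {\em run} on it. A run makes steps on this cluster and its
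successors, until the successor is complete or has at least $2^{k+1}$
cells. It is divided into {\em rounds} as follows.

Let $X_0$ be the current cluster when a round begins, and let
$X_1,X_2,\dots$ be its iterated successors. These sets are already
determined at that time. If $|X_w|<2^{k+1}$, then $X_w$ cannot contain
a second incomplete cluster. So Proposition~\ref{prop:release} applies,
with $N=2^{k+1}$, to those blocks which were present at the beginning
of the round and lie in $X_w$. Before making the step on $X_w$ we check
whether the event of the proposition has occurred. If it has, we add
$V$ to the subspace of the new block $X_w^{+\ell}$, and the round ends
with this step. The round also ends when the run does.

Runs and phases are finite. A run leaves behind a cluster which is
complete or has at least $2^{k+1}$ cells. Hence the runs of phase $k$
start from distinct clusters which were present when the phase began.
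A run can therefore be identified by a {\em name} $(k,v)$, where $v$ is
any cell of its initial cluster.

Let $t_*=\kappa^{-3}$. A run of phase $k$ with $t$ steps is said to
have {\em excess} $\max\{0,\lfloor t/t_*\rfloor-(k+1)^2\}$. We claim
that, given the past at the start of the run,
\begin{equation}\label{eq:excess}
 \Pr(\text{excess}\ge m)\le\e^{-\ell((k+1)^2+m)}\qquad(m\ge1).
\end{equation}
Indeed, by Proposition~\ref{prop:release} the number $\tau$ of steps in
a round satisfies $\Pr(\tau>w+1)\le\e^{-\kappa(w-w_0)/2}$, given the
past. So its conditional exponential moment obeys
\[
 \E\,\e^{\kappa\tau/4}\le C\kappa^{-1}\e^{\kappa w_0/4}\le\ell^{C(k+1)} .
\]
The initial defect is less than $2^{k+1}$, and every round but the last
reduces the defect by at least the fraction $\kappa$. A run thus has at
most $2(k+1)/\kappa$ rounds. Therefore
\[
 \E\,\e^{\kappa t/4}\le\exp\big(C\kappa^{-1}(k+1)^2\log\ell\big),
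\]
and Markov's inequality gives \eqref{eq:excess}.

\subsection{A Peierls argument}

We attach one {\em mark} to each bad cell, and $m$ marks to each
finished run of excess $m\ge1$. The marks of a run are placed together,
at any cell of the cluster on which its last step was made.

Let $x,y$ lie in a cluster $X$. A {\em witness} for $x,y$ consists of
two things. The first is a collection of bad cells of $X$ and of
finished runs which started inside $X$, carrying $m\ge1$ marks in
total. The second is a set $T\subset\Z^d$, connected by steps of length
one, which contains $x$, $y$ and the places of these marks. The set $T$
need not lie in $X$.

\begin{lem}\label{lem:witness}
There is $\alpha\in[1,\ell^C]$ such that, at any time between runs, any
two cells of a cluster have a witness with $|T|\le\alpha m$.
\end{lem}

\begin{proof}
We call $|T|+2\ell$ the {\em cost} of a witness, and use two
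constructions.

(a) Two cells of $X^{+\ell}$ can be joined to cells of $X$ by adding at
most $2\ell$ cells to $T$.

(b) Let a cluster be divided into disjoint parts. Two of its cells are
linked by a chain of distinct parts, with gaps of at most $2\ell$
between consecutive ones. Take in each part a witness for the entry and
exit cells, and bridge the gaps. No mark is used twice, and the cost of
the result is at most the sum of the costs.

We define $\alpha_0\le\alpha_1\le\cdots$ such that, when phase $k$
begins, all pairs in a cluster have witnesses of cost at most
$\alpha_km$. By (b), applied to single bad cells, we may take
$\alpha_0=3\ell t_*$.

Consider a run of phase $k$ with $t$ steps and excess $m'$. Let $X$ be
the cluster on which its last step is made, so that
$2^k\le|X|<2^{k+1}$. The clusters absorbed before this step have fewer
than $2^k$ cells, so they have not changed since the phase began. By
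(a), (b) and induction on the steps, any $x,y\in X$ have a witness with
$m_0\ge1$ marks and cost at most $\alpha_km_0+2\ell(t-1)$. Add the marks
of the run, placed at $x$, and let $m=m_0+m'$. Since
$t\le t_*(2(k+1)^2+m')$, we get
\begin{equation}\label{eq:phi}
 |T|+4\ell\le\alpha_km+\Phi_k,\qquad\Phi_k=4\ell t_*(k+1)^2 .
\end{equation}

It suffices to find, for all $x,y\in X$, a witness with
$|T|+4\ell\le\alpha_{k+1}m$. Then (a), (b) and induction on the runs of
the phase show that the cluster produced by the last step has witnesses
of cost at most $\alpha_{k+1}m$.

Put $\zeta_k=2^{-k/(4d)}$. Choose $k_0\le C\log\ell$ such that
$\zeta_k\le1/8$ and $\Phi_k\le1/\zeta_k$ for all $k\ge k_0$. For
$k<k_0$ take $\alpha_{k+1}=\alpha_k+\Phi_k$. For $k\ge k_0$ take
$\alpha_{k+1}=\alpha_k/(1-\zeta_k)$, and distinguish two cases.

If $|x-y|\ge\zeta_k^{-2}$, then $\Phi_k\le\zeta_k|T|$, and
\eqref{eq:phi} gives the required bound. Otherwise, since $|X|\ge2^k$,
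there is $z\in X$ with $|x-z|\ge\zeta_k^{-4}/3$. Use \eqref{eq:phi} for
$x,z$, and add a path from $x$ to $y$. The enlarged set satisfies
\[
 |T|+4\ell\le\alpha_km+\Phi_k+\zeta_k^{-2}\le\alpha_km+\zeta_k|T| ,
\]
which again suffices.

Since $\sum_k\zeta_k\le C$, we conclude that
$\alpha:=\sup_k\alpha_k\le C(\alpha_0+\sum_{k<k_0}\Phi_k)\le\ell^C$.
\end{proof}

\begin{prop}\label{prop:tails}
Let $v_1,\dots,v_p$ be cells and let $s_1,\dots,s_p\ge0$. The
probability that, at some time between runs, the $v_i$ lie in distinct
clusters of sizes at least $s_i$ is at most
\begin{equation}\label{eq:tails}
 \prod_{i=1}^p\e^{-c\ell-2s_i/\alpha}.
\end{equation}
Almost surely the procedure ends with a family $\cP$ of complete
screened blocks. Then $G=(H^\Omega-E)^{-1}$ exists, and
\begin{equation}\label{eq:final}
 \norm G_\cP\le C\ell^2 .
\end{equation}
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:witness} to $v_i$ and a cell of its cluster
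farthest from it. This gives a witness with
$m_i\ge\max\{1,s_i/(2\alpha)\}$ marks. The witnesses for different $i$
use different bad cells and different runs.

We describe a witness with $m$ marks as follows. List the places
$z_1,\dots,z_m$ of the marks in the order in which they are met by a
depth-first walk on a spanning tree of $T$, starting from $z_0=v_i$.
Keep the marks of each run consecutive. Then
$\sum_n|z_n-z_{n-1}|\le2\alpha m$, so the number of possible lists is
at most
\[
 \e^{2m}\Big(\sum_{z\in\Z^d}\e^{-|z|/\alpha}\Big)^m\le(C\alpha)^{dm}.
\]
Next record whether each mark is a bad cell, the first mark of a run,
or a further mark of a run. This gives at most $3^m$ choices. Finally,
give a name $(k,v)$ for each run. A cluster with fewer than $2^{k+1}$
cells has diameter at most $\ell2^{k+2}$. So once $k$ and the place of
the marks are known, there are at most $(\ell2^{k+4})^d$ choices of $v$.

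Fix such descriptions for all $i$. The listed bad cells are distinct,
and each contributes a factor $\e^{-c\ell}$ by \eqref{eq:bad}. The
listed names must belong to distinct runs. Whether a run bears a given
name is known when it starts. By successive conditioning, each listed
run therefore contributes the factor in \eqref{eq:excess}.

Since $\sum_k(\ell2^{k+4})^d\e^{-\ell(k+1)^2}\le1$, the probability in
question is at most
\[
 \prod_{i=1}^p\ \sum_{m\ge\max\{1,s_i/(2\alpha)\}}
 \big(3(C\alpha)^d\e^{-c\ell}\big)^m .
\]
As $\alpha\le\ell^C$, this gives \eqref{eq:tails}, with a smaller $c$.

Every cluster contains a cell of the finite set $\Omega$. If the
procedure did not end, there would be clusters of arbitrarily large
size, and by \eqref{eq:tails} this has probability zero. At the end all
of $bb^*$ has been removed, so $H^\cP_\omega=H^\Omega$. Now
\eqref{eq:final} is Lemma~\ref{lem:glue}(1).
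\end{proof}

We now fix $\ell$ so that all of the above holds and, with $c$ as in
\eqref{eq:tails},
\begin{equation}\label{eq:half}
 \e^{-c\ell}\Big(\sum_{z\in\Z^d}\e^{-|z|/\alpha}\Big)^2\le\frac12 .
\end{equation}

\subsection{Resolvent bounds\textemdash proof of Theorem~\ref{thm:fixed}}
\label{sec:prooffixed}

Part (1) was proved after Lemma~\ref{lem:gap}. For part (2), let $\cP$
be the final family. Call a cluster {\em large} if its size is at least
$L^{1/5}$. We first show that, outside an event of probability
$CL^d\e^{-L/(4\alpha)}$:
\begin{enumerate}
\item[(I)] the sizes of the large clusters which meet
$\Lambda_{5L}(x)$ add up to at most $L/4$;
\item[(II)] $\rho_\cP(v,v')\ge L/4$ whenever $v\in\Lambda_{6L}(x)$ and
$|v-v'|\ge3L/4$.
\end{enumerate}

By \eqref{eq:tails}, (I) fails with probability at most
\[
 \e^{-L/(4\alpha)}\sum_{p\ge1}
 \Big(CL^d\sum_{s\ge L^{1/5}}\e^{-s/\alpha}\Big)^p
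 \le\e^{-L/(4\alpha)} .
\]
Suppose that (II) fails at $v$. Collapsing whole clusters can only
shorten $\rho_\cP$, and a shortest route then visits each cluster at
most once. So there are $p\ge1$ distinct clusters, with entry and exit
cells $v_i,v_i'$, such that, with $v_0'=v$,
\[
 \sum_i|v_i-v_{i-1}'|\le L/4,\qquad\sum_i|v_i'-v_i|\ge L/2 .
\]
For given cells, \eqref{eq:tails} bounds the probability of this by
\[
 \e^{-L/(4\alpha)}\prod_{i=1}^p
 \e^{-c\ell}\,\e^{-|v_i-v'_{i-1}|/\alpha}\,\e^{-|v_i'-v_i|/\alpha}.
\]
By \eqref{eq:half}, the sum over the cells and over $p$ is at most
$\e^{-L/(4\alpha)}$. It remains to sum over $v$.

Assume (I) and (II). Let $\cR$ be the set of $r\in\{1,\dots,5L\}$ for
which $\Sigma_r$ meets no large cluster. By (I) it is ample. For
$r\in\cR$, let $\Sigma_r'$ be the union of $\Sigma_r\setminus S$ and
the sets $\partial X$, where $X$ runs over the clusters meeting
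$\Sigma_r$. Let $\Sigma_r''$ be the union of the corresponding sets
$X^{+1}$. Both sets lie within distance $L^{1/5}$ of $\Sigma_r$, and
$\Sigma_r'$ is disjoint from $S$.

Applying \eqref{eq:uc} to each of these clusters, we get for
$f\in H^2(\R^d)$
\[
 \norm{\1_{[r]}f}\le\e^{CL^{2/5}}\Big(\norm{\1_{\Sigma_r'}f}
 +\norm{\1_{\Sigma_r''}(H^\Omega-E)f}\Big).
\]
Use this for $f$ in the range of $G\1_{[r']}$. Then take adjoints, and
use it with $r'$ in place of $r$ for $f$ in the range of
$G\1_{\Sigma_r'}$. The result is
\[
 \norm{\1_{[r]}G\1_{[r']}}\le\e^{CL^{2/5}}
 \Big(\big\|\1_{\Sigma_r'}G\1_{\Sigma_{r'}'}\big\|+\iota\Big),
\]
where $\iota=0$ if $|r-r'|\ge L$, and $\iota=1$ otherwise.

By \eqref{eq:final} and the Schur test, the norm on the right is at
most $C$. If $|r-r'|\ge L$, it is at most $C\e^{-aL/4}$ by (II). This
proves \eqref{eq:regular} and the probability bound, with
$c_0=\min\{a/5,1/(5\alpha)\}$. \qed

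\section{Applications: lattice operators}\label{sec:lattice}

\subsection{Decay of the correlator}

We list the changes needed for the first assertion of
Theorem~\ref{thm:lattice}. Intersect all cubes with $\Z^d$, replace
integrals by sums, and let $u_j$ be $\lambda$ times the indicator of
$\{j\}$. A site touches only its own cell. The wall sites are those
within distance two of another cell. Take $\varphi=1$, let $\cD$ be the
identity, and replace all Sobolev spaces by $\ell^2(\Z^d)$.

\noindent(1) {\em Cutoffs.} Let $\theta_A$ be the indicator of the
sites within distance one of $Q_A$, and let $\Gamma_A$ be the set of
sites at distance one or two from $Q_A$. Put
$m_A=[-\Delta,\theta_A]$. This operator has norm at most $2d$, and its
only non-zero entries are between neighboring sites of $\Gamma_A$. So
\eqref{eq:m} and \eqref{eq:cacc} hold. Since $m_A$ may link adjacent
cells, the kernel estimates of Section~\ref{sec:blocks} acquire a sum
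over at most $3^d$ neighbors in $\partial A$. This changes only the
constants.

\noindent(2) {\em The gap.} Lemma~\ref{lem:gap} follows from the
discrete Poincar\'e inequality. Conjugation by $\e^\phi$ changes the
real part of $-\Delta$ by at most
$2d(\cosh(3a/\ell)-1)\le Ca\ell^{-2}$.

\noindent(3) {\em Unique continuation.} Let $f$ be supported in a slab
$1\le j_1\le s$, and let $g=(H^\Omega_\eta-E)f$. This equation expresses
each layer of $f$ boundedly through $g$ and the two preceding layers.
Hence $\norm f\le\e^{Cs}\norm g$. So \eqref{eq:carleman} holds, and
\eqref{eq:uc} holds with the better factor $\e^{C\ell s}$.

\noindent(4) {\em Local compactness.} The bound \eqref{eq:trace} is
trivial. In Lemma~\ref{lem:center} take $\Pi=\1_{\Lambda_L(x)}$.

The continuum structure was used nowhere else. Theorem~\ref{thm:fixed},
Proposition~\ref{prop:tails} and Theorem~\ref{thm:main} therefore hold
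on the lattice.

\subsection{Continuity of the density of states}\label{sec:dos}

Let the couplings be i.i.d., let $E\in I$, and let $\Omega$ be a cube
of $n^d$ cells, with $n$ large. By \eqref{eq:tails}, with probability
at least $1-1/n$ all final clusters have size at most
$\alpha(d+1)\log n$. In that case (3) above gives
\[
 \norm f\le n^C\Big(\norm{(1-\1_S)f}+\norm{(H^\Omega-E)f}\Big).
\]
Using this twice, as in Section~\ref{sec:prooffixed}, and then
\eqref{eq:final}, we get $\norm G\le n^{C_2}$ with a constant $C_2$. So
$H^\Omega$ has no spectrum in $I_n=(E-n^{-C_2},E+n^{-C_2})$.

Deleting the hopping terms across the boundary of $Q_\Omega$ is a
perturbation of rank at most $Cn^{d-1}$. Hence the compression of $H$
to $Q_\Omega$ has at most $Cn^{d-1}$ eigenvalues in $I_n$. On the
exceptional event it has at most $Cn^d$, so the expected number is at
most $Cn^{d-1}$.

Now tile a much larger cube with translates of $Q_\Omega$, and decouple
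the tiles at the same cost in rank per tile. In the limit, the density
of states measure of $I_n$ is at most $C/n$. This proves the second
assertion of Theorem~\ref{thm:lattice}, with $\varsigma=1/C_2$. \qed

\appendix

\section{Technical facts}\label{app:tech}

Here $H$ stands for any of the operators $H^\Omega_\eta$, and
$|E|\le2$. We use only that their potentials are uniformly bounded.

\noindent(1) {\em Cutoffs.} For a finite set $A$ of cells let
$\Gamma_A=\{q:0<\dist(q,Q_A)<1\}\subset Q_{\partial A}$. By
mollification we get a smooth $\theta_A$ with values in $[0,1]$, which
equals one within distance $1/4$ of $Q_A$ and vanishes beyond distance
$1/2$. Its first and second derivatives are bounded in terms of $d$.
Since $\cD^*(g_0,g)=g_0-\nabla\cdot g$, we have
\begin{equation}\label{eq:m}
 [-\Delta,\theta_A]f=\cD^*(m_Af),\qquad
 m_A=(\Delta\theta_A,\,2\nabla\theta_A).
\end{equation}
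The interior gradient estimate (Caccioppoli's inequality) in $\Gamma_A$
gives, for $f\in H^2(\R^d)$,
\begin{equation}\label{eq:cacc}
 \norm{[-\Delta,\theta_A]f}\le C\Big(\norm{\1_{\partial A}f}
 +\norm{\1_{\partial A}(H-E)f}\Big).
\end{equation}

\noindent(2) {\em Unique continuation.} If $f\in H^2(\R^d)$ is
supported in a cube of side $s\ge1$, then
\begin{equation}\label{eq:carleman}
 \norm f\le\e^{Cs^2}\norm{(H-E)f}.
\end{equation}
This is an elementary Carleman estimate. By approximation and
translation, assume that $f$ is smooth and that $1\le q_1\le s+2$ on
its support. Let $\phi=\tau q_1^2/2$ and $g=\e^\phi f$. The symmetric
and antisymmetric parts of $\e^\phi(-\Delta)\e^{-\phi}$ are
$-\Delta-\tau^2q_1^2$ and $2\tau q_1\partial_1+\tau$. Their commutator
is $-4\tau\partial_1^2+4\tau^3q_1^2$. Hence
$\|\e^\phi\Delta f\|^2\ge4\tau^3\norm g^2$. If $2\tau^{3/2}$ exceeds
the supremum of the potential by at least three, this gives
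$\|\e^\phi f\|\le\|\e^\phi(H-E)f\|$, and \eqref{eq:carleman} follows.

Combining \eqref{eq:carleman} with \eqref{eq:cacc}, we get for a set
$A$ of cells with $1+\diam A\le s$
\begin{equation}\label{eq:uc}
 \norm{\1_Af}\le\norm{\theta_Af}\le\e^{C\ell^2s^2}
 \Big(\norm{\1_{\partial A}f}+\norm{\1_{A^{+1}}(H-E)f}\Big).
\end{equation}

\noindent(3) {\em Local traces.} By the Feynman--Kac formula the kernel
of $\e^{-H}$ is uniformly bounded. Therefore
\begin{equation}\label{eq:trace}
 \Tr\1_vP_{(-\infty,1]}(H)\1_v\le\e\,\Tr\1_v\e^{-H}\1_v\le C\ell^d .
\end{equation}

\section{A small-ball bound for monotone matrix functions}
\label{app:ball}

Let $J_0\supset J_1\supset\dots\supset J_w$ be countable sets with
$|J_0\setminus J_w|\le N'$, where $N'\ge1$. Let $\eta_j$,
$j\in J_0\setminus J_w$, be independent variables in $[0,1]$ with
variances at least $\sigma^2$.

On the cube $[0,1]^{J_0\setminus J_w}$, let $F$ and $A_j$, $j\in J_0$,
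be continuous functions with values in the Hermitian $n\times n$
matrices. Assume that $A_j\ge0$, that the sums
$M_i=\sum_{j\in J_i}A_j$ converge, and that
$\partial F/\partial\eta_j=A_j$ for $j\in J_0\setminus J_w$. Recall
that a $k$-kernel is a non-negative kernel with row and column sums at
most $k$.

\begin{lem}\label{lem:ball}
Let $K\ge100/\sigma^2$, $\kappa=K^{-16}$, $0<\eps\le K^{-30}$ and
$\Xi\ge1$. Suppose that the following hold for every $\eta$ in the cube.
\begin{enumerate}
\item[(B1)] There is a $K$-kernel $t_\eta$ such that
$A_j(\eta)\le\sum_{j'\in Y}t_\eta(j,j')A_{j'}(\eta')$ whenever
$j\in Y\subset J_0$ and $\eta'$ differs from $\eta$ only in $Y$.
\item[(B2)] For each $i<w$ there is an $\eps$-kernel $t$ such that
$A_j(\eta)\le\sum_{j'\in J_i}t(j,j')A_{j'}(\eta)$ for all
$j\in J_{i+1}$.
\item[(B3)] $\ker F(\eta)\cap\ker M_w(\eta)=\{0\}$.
\end{enumerate}
Let $\cF$ be the event that $|\ip h{Fh}|\le\Xi\ip h{M_wh}$ for all $h$
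in some subspace $\cU$ of codimension less than $2\kappa n$. Then
\[
 \Pr(\cF)\le(1-\kappa/2)^{w-w_0},\qquad w_0=1+\lceil\log(\Xi N')\rceil .
\]
\end{lem}

The rate $\kappa$ depends neither on $n$ nor on $N'$. This is what
produces exponential tails in Section~\ref{sec:growth}.

\begin{proof}
Let $p_i$ be the supremum of the conditional probability of $\cF$ over
all values of the variables outside $J_i$. We shall prove that, for
$i<w-w_0$,
\begin{equation}\label{eq:recursion}
 p_i\le(1-\kappa)p_{i+1}+\sum_{k=1}^{w-i-1}4K^4\eps^k\,p_{i+k+1}.
\end{equation}
Put $\vartheta=1-\kappa/2$. The bound $p_i\le\vartheta^{w-w_0-i}$ is
trivial for $i\ge w-w_0$. For smaller $i$ it follows from
\eqref{eq:recursion} by downward induction, because
\[
 \frac{1-\kappa}\vartheta+\sum_{k\ge1}4K^4\eps^k2^{k+1}
 \le1-\frac\kappa2+32K^4\eps\le1 .
\]
The case $i=0$ is the lemma.

Fix $i<w-w_0$ and the variables outside $J_i$, in such a way that $\cF$
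can still occur. From now on $\E$ and $\Pr$ refer to the remaining
variables. Put $Y=J_i\setminus J_{i+1}$ and $B_j=\E A_j$.

{\em Step 1: normalization.} Averaging (B1) over $\eta'$ gives
\begin{equation}\label{eq:avg}
 A_j(\eta)\le\sum_{j'\in J_i}t_\eta(j,j')B_{j'}\qquad(j\in J_i).
\end{equation}
By (B1) the matrix $\E M_i$ is finite. By (B2), $M_{k+1}\le\eps M_k$,
and so $\E M_i\le2\sum_{j\in Y}B_j$. Therefore
\begin{equation}\label{eq:Mw}
 M_w(\eta)\le2K\eps^{w-i}\sum_{j\in Y}B_j .
\end{equation}

On $\cF$ the form $\Xi M_w-F$ is non-negative on $\cU$, and it vanishes
at each $h\in\cU\cap\ker M_w$. Hence $F$ maps $\cU\cap\ker M_w$ into
$\cU^\perp$, and it does so injectively by (B3). It follows that
$\dim\ker M_w<4\kappa n$. By \eqref{eq:Mw}, the rank $m$ of
$\sum_YB_j$ is at least $n/2$.

Compress all matrices to the range of $\sum_YB_j$, and minimize
$\sum_Y\Tr(g^*B_jg)^2$ over the $m\times m$ matrices $g$ with
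$|\det g|=1$. This function is at least
$|Y|^{-1}\Tr(g^*\sum_YB_j\,g)^2$, which tends to infinity with
$\norm g$. So the minimum is attained. Varying a minimizer to
$g\e^{sT}$, with $T$ Hermitian and traceless, shows that
$\sum_Y(g^*B_jg)^2$ is a multiple of the identity. Rescale $g$, and
replace every matrix $T$ by $g^*Tg$. All matrix inequalities are
preserved, and now
\begin{equation}\label{eq:iso}
 \sum_{j\in Y}B_j^2=1 .
\end{equation}
From here on $\tr=m^{-1}\Tr$ and $\norm T_p=(\tr|T|^p)^{1/p}$.

By \eqref{eq:iso}, $B_j\le1$ for $j\in Y$. So \eqref{eq:Mw} and the
choice of $w_0$ give $\Xi M_w\le2K\eps\le\sqrt\eps$. On $\cF$ the
compression of $F$ to a subspace of codimension at most $4\kappa m$
therefore has norm at most $\sqrt\eps$. Consequently,
\begin{equation}\label{eq:lowrank}
 \text{on $\cF$, there is $F'$ of rank at most $8\kappa m$ with }
 \norm{F-F'}_2\le\sqrt\eps .
\end{equation}

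{\em Step 2: fluctuations.} Put
$s_k(\eta)^2=\sum_{j\in J_{i+k}}\norm{A_j(\eta)}_2^2$ and
$\bar s^2=\sum_{j\in J_i}\norm{B_j}_2^2<\infty$. If $0\le T\le T'$, then
$\norm T_2\le\norm{T'}_2$. The Schur test, applied to \eqref{eq:avg}
and (B2), thus gives $s_0\le K\bar s$ and $s_{k+1}\le\eps s_k$. By
\eqref{eq:iso} and Jensen's inequality,
\[
 \bar s^2\le1+\E s_1^2\le1+\eps^2K^2\bar s^2 .
\]
Hence $\bar s\le2$ and $s_k\le2K\eps^k$.

Let $F_k$ be the average of $F$ over the variables in $J_{i+k}$, and
let $D_k=F_{k+1}-F_k$ for $0\le k<w-i$. By (B1) with $Y=\{j\}$, changing
$\eta_j$ changes $F$ by a semidefinite matrix whose modulus is at most
$KA_j(\eta)$. The Efron--Stein inequality \cite[Theorem~3.1]{BLM} bounds
the variance of a function of independent variables by half the sum of
its mean square changes when one variable is resampled. Applied to each
matrix entry, it gives
\begin{equation}\label{eq:ES}
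 \E\norm{D_k}_2^2\le\E\norm{F-F_k}_2^2\le K^2\,\E s_k^2\le4K^4\eps^{2k}.
\end{equation}

{\em Step 3: the first layer moves many directions.} Let $\cE$ be the
event that $F_1$ is within $3\sqrt\eps$, in $\norm\cdot_2$, of a matrix
of rank at most $8\kappa m$. It depends only on the variables in $Y$.
We claim that
\begin{equation}\label{eq:PZ}
 \Pr(\cE)\le1-\kappa .
\end{equation}

Let $\xi_j=\eta_j-\E\eta_j$ and $Z=\sum_{j\in Y}\xi_jB_j$. In
$\E\tr Z^4$ only the terms with paired indices survive. We have
$|\xi_j|\le1$ and $0\le\tr(B_jB_kB_jB_k)\le\tr(B_j^2B_k^2)$. So
\eqref{eq:iso} gives $\E\tr Z^4\le3$.

Let $\eta'$ be $\eta$ with the coordinate $j$ resampled. By (B1), on the
whole line in direction $j$ the matrix $A_j$ is at least $K^{-1}$ times
its average over $\eta_j$. Hence
\[
 \E(\xi_jF)=\tfrac12\E\big((\eta_j-\eta_j')(F(\eta)-F(\eta'))\big)
 \ge\sigma^2K^{-1}B_j .
\]
With \eqref{eq:iso} this gives $\E\tr(ZF_1)=\E\tr(ZF)\ge\sigma^2/K$.
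Since $\E Z=0$, H\"older's inequality shows that, for any constant
matrix $F_*$ and $T=F_1-F_*$,
\begin{equation}\label{eq:lower}
 \sigma^2/K\le3^{1/4}\big(\E\norm T_{4/3}^{4/3}\big)^{3/4}.
\end{equation}

Suppose that \eqref{eq:PZ} fails. By \eqref{eq:ES},
$\Pr(\norm{D_0}_2>4K^2)\le1/4$. So some point of $\cE$ has
$\norm{D_0}_2\le4K^2$. Let $F_*$ be the value of $F_1$ at that point.
Since $F_0$ is constant, $(\E\norm T_2^2)^{1/2}\le6K^2$.

On $\cE$, the matrix $T$ is within $6\sqrt\eps$ of a matrix $T'$ of rank
at most $16\kappa m$. For such a matrix
$\norm{T'}_{4/3}\le(16\kappa)^{1/4}\norm{T'}_2$. Thus on $\cE$
\[
 \norm T_{4/3}\le2\kappa^{1/4}\norm T_2+12\sqrt\eps .
\]
The complement of $\cE$ has probability less than $\kappa$. By
H\"older's inequality it contributes at most $6K^2\kappa^{1/4}$ to the
$L^{4/3}$ norm in \eqref{eq:lower}. Altogether,
\[
 \sigma^2/K\le3^{1/4}\big(18K^2\kappa^{1/4}+12\sqrt\eps\big)\le40K^{-2}.
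\]
This contradicts $K\ge100/\sigma^2$, and \eqref{eq:PZ} is proved.

{\em Step 4: the recursion.} Suppose that $\cF$ occurs, and that
$\norm{D_k}_2\le\eps^{k/2}$ for all $k\ge1$. Then
$\norm{F-F_1}_2\le2\sqrt\eps$, and $\cE$ occurs by \eqref{eq:lowrank}.
Since $\cE$ is determined by the variables outside $J_{i+1}$, we have
$\Pr(\cF\cap\cE)\le(1-\kappa)p_{i+1}$.

For $k\ge1$, the event $\norm{D_k}_2>\eps^{k/2}$ is determined by the
variables outside $J_{i+k+1}$. By \eqref{eq:ES} its probability is at
most $4K^4\eps^k$. Its intersection with $\cF$ thus has probability at
most $4K^4\eps^kp_{i+k+1}$. Adding these bounds gives
\eqref{eq:recursion}.
\end{proof}

\end{document}
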